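# Coarse-graining at the critical point: renormalized Hamiltonians and error estimates for high-dimensional Ising systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study block-spin coarse-graining of the Ising model at its critical point, with arbitrarily large cells. The results cover spread-out finite-range interactions in every dimension $d\ge5$, and the nearest-neighbor interaction in high dimension. For the Gaussian block-spin transformation of Bell and Wilson we prove that the coarse-grained measure is a Gibbs measure. Its many-body interactions decay exponentially, uniformly in the cell size and in the block-spin configuration. The whole renormalization group trajectory of the critical model therefore consists of Hamiltonians, and we prove that they converge to the Gaussian fixed point. Truncating the interactions at a distance of $p$ cells gives schemes whose specific relative entropy error is exponentially small in $p$, again uniformly in the cell size. The proof uses no division into small and large fields. It rests on a new bound, valid in every external field, for the variance of linear observables with zero mean in each cell.

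## 1. Introduction

Coarse-graining replaces a lattice system by a model with one variable per cell. To be useful, in simulation or in theory, the coarse model must have a Hamiltonian whose interactions are essentially of short range. Katsoulakis, Plecháč, Rey-Bellet and Tsagkarogiannis [21] constructed such a Hamiltonian for Ising systems with a potential $V$ of range $L$ and cells of side $q$. They expanded it in many-body terms and bounded the truncation error in specific relative entropy. Their convergence condition is that $\beta q^{d+1}\|\nabla V\|_\infty/L$ be small, so the cells must be much smaller than the interaction range.

Coarse-graining is most needed in the opposite regime. At a critical point the correlation length is infinite, and one wants to let $q\to\infty$ while keeping control of the coarse interactions. That this is possible is the basic hypothesis of Wilson's renormalization group [27]: the coarse Hamiltonians should exist, be local, depend smoothly on the temperature, and converge to a fixed point.

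The hypothesis is not automatic. Griffiths and Pearce [17] questioned it, and van Enter, Fernández and Sokal [14] proved that block-spin measures can fail to be Gibbsian. The positive results closest to ours are the following.

- Cassandro and Gallavotti [8] proposed that fixing the block spins makes a critical system non-critical. Numerical support was given in [6].
- Haller and Kennedy [18] proved that one step of two planar transformations is well defined near the critical temperature.
- Bertini, Cirillo and Olivieri [7] proved Gibbsianness of block averaging, and convergence to the trivial fixed point, under a strong mixing condition that excludes the critical point. See [2] for another recent result away from criticality.
- The constructive method of Gawędzki and Kupiainen [16] and of Balaban (see [11]) controls critical iterations for weakly coupled continuous spins. It gives a Hamiltonian where the block spins are small and treats the large-field regions separately.

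We consider the transformation of Bell and Wilson [5], which is also the one used in Balaban's method:
$$
e^{-\bar H(\phi)}=\mathrm{const}\cdot\int \exp\Big(-\frac a2\sum_k\big(\phi_k-M_k(\sigma)\big)^2\Big)\,\mu(d\sigma). \tag{1.1}
$$
Here $\mu$ is the Ising measure, $M_k$ is the magnetization of the $k$-th cell divided by $q^{(d+2)/2}$, and $a>0$ does not depend on $q$. For the high-dimensional models described below we prove Wilson's hypothesis at the critical point. The Hamiltonian has an expansion
$$
\bar H=\bar H^{(0)}+\bar H^{(1)}+\cdots ,
$$
in which the $p$-th term has radius $p$ and size $O(e^{-\theta p})$. The constants are independent of $q$, and the bounds hold for all block-spin configurations. As $q\to\infty$, $\bar H$ converges to the Gaussian fixed point. We are not aware of an earlier proof that the iterates of a block-averaging transformation of a critical, non-hierarchical Ising model remain in a bounded set of Hamiltonians.

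The difficulty is that conditioning on $\phi$ creates an arbitrary external field together with an antiferromagnetic interaction inside each cell. Ferromagnetic correlation inequalities no longer apply, and the interaction cannot be treated as a perturbation of a critical system. We write the conditioned system as a mixture of slightly subcritical ferromagnets in random fields and prove that the mixing measure is uniformly log-concave. The combination of such a representation with the inequality of Ding, Song and Sun [12] is due to Bauerschmidt and Dagallier [4], following [3]. That combination alone does not give convexity at the critical point. The new ingredient is Proposition 3.3: in any external field, the variance of a mode with zero cell averages is less than one half of the zero-field susceptibility.

We do not treat the noiseless transformation $a=\infty$ used in [21], dimensions $d\le4$, or the nearest-neighbor model in all dimensions $d\ge5$.

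The paper is organized as follows. Section 2 states the results and outlines the method. Section 3 contains the covariance bounds. In Section 4 we analyze the conditioned system and construct the effective interactions. Section 5 treats the fixed point and the truncated schemes. Appendix A contains an estimate on the zero-field two-point function.

## 2. Main results and outline of the method

### 2.1. Microscopic models

We write $|x|$ for the sup norm on $\mathbb Z^d$, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ for the $\ell^2$ inner product and the vector or operator norm. For matrices, $\le$ is the entrywise order and $\preceq$ is the order of quadratic forms. A function on $\mathbb Z^d$ is identified with its convolution operator, and a hat denotes the Fourier transform.

For finite $\Lambda\subset\mathbb Z^d$ and $h\in\mathbb R^\Lambda$, the Ising measure on $\{\pm1\}^\Lambda$ is
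$$
\mu_{\Lambda,\beta,h}(\sigma)\propto\exp\Big(\frac\beta2\langle\sigma,J\sigma\rangle+\langle h,\sigma\rangle\Big).
$$
We normalize $J$ by $J(0)=0$ and $\sum_xJ(x)=1$, and consider two families.

*Example 1: Nearest-neighbor interaction.* Here $J(x)=1/2d$ for $|x|_2=1$, and $d\ge d_0$. We put $L=1$.

*Example 2: Finite-range interactions.* Here $J(x)$ is proportional to $V(x/L)$ for $x\ne0$, with $d\ge5$ and $L\ge L_0(d,V)$. The function $V\ge0$ is supported in $[-1,1]^d$, has the symmetries of the lattice, and satisfies $V(0)>0$. It is either continuous or the indicator of the cube.

In both cases $J$ is supported in $|x|\le L$. Moreover, with $c_1>0$ independent of $L$ (see [20, Section 1.2.1]),
$$
1-\hat J(\zeta)\ge c_1\min\{1,L^2|\zeta|_2^2\},\qquad \zeta\in[-\pi,\pi]^d. \tag{2.1}
$$

Let $G^\Lambda_\beta(x,y)$ be the zero-field two-point function, set to zero if $x$ or $y$ lies outside $\Lambda$. It increases with $\Lambda$ and with $\beta$. Let $G_\beta$ be its limit as $\Lambda\uparrow\mathbb Z^d$, let $\chi(\beta)=\sum_xG_\beta(x)$, and let $\beta_c=\sup\{\beta:\chi(\beta)<\infty\}$.

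We use three known results of the lace expansion. For every $\epsilon>0$, if $d_0$ or $L_0$ is large enough, then:

- **(A1)** $\sum_xJ(x)^2\le\epsilon$ and $\sum_{x\ne0}G_{\beta_c}(x)^2\le\epsilon$.
- **(A2)** For $\beta<\beta_c$,
$$
\frac{1-\epsilon}{\chi(\beta)^{-1}+\beta(1-\hat J(\zeta))}\le\hat G_\beta(\zeta)\le\frac{1+\epsilon}{\chi(\beta)^{-1}+\frac\beta2(1-\hat J(\zeta))}.
$$
- **(A3)** $G_{\beta_c}(x)=(A+o(1))|x|_2^{2-d}$ as $x\to\infty$, with $A>0$.

Statements (A1) and (A2) follow from Theorem 1.1 of [20] and its corollary on the bubble diagram, using $\frac12\beta J\le\tanh\beta J\le\beta J$. Statement (A3) is the main result of [25]. The diagrammatic bounds behind these results are corrected in [26]. We fix $\epsilon\le10^{-4}$, smaller than an absolute constant determined in Appendix A.

### 2.2. Coarse-grained models

(a) *The coarse variables.* The cells are $Q_k=qk+\{0,\dots,q-1\}^d$, $k\in\mathbb Z^d$. With independent standard normal variables $\xi_k$, put
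$$
M_k(\sigma)=q^{-(d+2)/2}\sum_{x\in Q_k}\sigma_x,\qquad \phi_k=M_k(\sigma)+a^{-1/2}\xi_k .
$$
We assume one of the following conditions on the precision $a$.

- **(P1)** $0<a\le10^{-4}c_1L^2$.
- **(P2)** In Example 2, $V$ is continuous and positive definite, $0<a\le sL^2$ with $s>0$ arbitrary, and $L\ge L_0(d,V,s)$.

(b) *The coarse Hamiltonian.* Let $\Lambda$ be a finite union of cells and $\bar\Lambda$ the set of their labels. Let $\bar\mu_\Lambda$ be the law of $(\phi_k)_{k\in\bar\Lambda}$ when $\sigma$ has law $\mu_{\Lambda,\beta,0}$. Its density is proportional to $e^{-\bar H_\Lambda}$, where $\bar H_\Lambda$ is given by (1.1) and normalized by $\bar H_\Lambda(0)=0$.

We write $f_{\Lambda,k}=\partial_k\bar H_\Lambda$. By spin-flip symmetry, $f_{\Lambda,k}(0)=0$. Let $\phi^{k,p}$ be equal to $\phi$ on $\{l:|l-k|\le p\}$ and zero elsewhere, with $\phi^{k,-1}=0$. Define
$$
U^{(p)}_{\Lambda,k}(\phi)=\phi_k\int_0^1\big[f_{\Lambda,k}(t\phi^{k,p})-f_{\Lambda,k}(t\phi^{k,p-1})\big]\,dt,\qquad \bar H^{(p)}_\Lambda=\sum_kU^{(p)}_{\Lambda,k}. \tag{2.2}
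$$
The term $U^{(p)}_{\Lambda,k}$ depends only on the variables within distance $p$ of $k$.

(c) *Iteration.* For an integer $\ell\ge2$, let $T_\ell$ be the random map
$$
(T_\ell\phi)_k=\ell^{-(d+2)/2}\sum_{l\in\ell k+\{0,\dots,\ell-1\}^d}\phi_l+\Big(\frac{1-\ell^{-2}}a\Big)^{1/2}\xi'_k ,
$$
with new independent standard normal variables $\xi_k'$. The total noise has variance $1/a$ again. Hence $T_\ell$ maps the coarse measure with cell size $q$ to the one with cell size $\ell q$, and the sizes $q\ell^n$ form a renormalization group trajectory.

### 2.3. Statement of the results

**Theorem 2.1** (Existence and uniform locality). *There are constants $q_0,\kappa_0,\theta,C_0>0$, depending only on $J$ and $a$, such that the following holds for all*
$$
q\ge q_0,\qquad \tfrac12\le\beta\le\beta_c+\kappa_0q^{-2}. \tag{2.3}
$$

1. *For every finite union of cells $\Lambda$ and every $\phi\in\mathbb R^{\bar\Lambda}$,*
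$$
|\partial_k\partial_l\bar H_\Lambda(\phi)|\le C_0e^{-\theta|k-l|}. \tag{2.4}
$$
*Moreover $\bar H_\Lambda=\sum_{p\ge0}\bar H_\Lambda^{(p)}$, and*
$$
|U^{(p)}_{\Lambda,k}(\phi)|\le C_0e^{-\theta p}\,|\phi_k|\sum_{|l-k|=p}|\phi_l|. \tag{2.5}
$$

2. *As $\Lambda\uparrow\mathbb Z^d$, $f_{\Lambda,k}$ converges uniformly on $\mathbb R^{\mathbb Z^d}$ to a function $f_k$, which is $C^\infty$ in $\beta$ on the interval (2.3). The terms (2.2) converge to a translation-invariant interaction that satisfies (2.5).*

3. *The coarse-grained image of every infinite-volume zero-field Gibbs measure is a Gibbs measure for this interaction. That is, for every finite set $D$ of cells, the conditional law of $(\phi_k)_{k\in D}$ given the other variables has almost surely a positive density $\varrho$ with $-\partial_k\log\varrho=f_k(\phi)$ for $k\in D$.*

By part 2, $f_k$ is a uniform limit of continuous local functions. The discontinuities found in [14] therefore do not occur at any configuration.

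Let $\bar\mu_*$ be the centered Gaussian measure with covariance
$$
\Gamma(k,l)=\frac{\delta_{kl}}a+A\int_{k+[0,1]^d}\int_{l+[0,1]^d}|x-y|_2^{2-d}\,dx\,dy .
$$
By scaling it is invariant under every $T_\ell$. Its Hamiltonian is $\frac12\langle\phi,\Delta_*\phi\rangle$, where $\hat\Delta_*=1/\hat\Gamma$. This is the Gaussian fixed point of [5].

**Theorem 2.2** (Convergence to the fixed point). *Let $\beta=\beta_c$, and write $f^{(q)}_k$ for $f_k$. For every $r<\infty$,*
$$
\lim_{q\to\infty}\ \sup_{\|\phi\|_\infty\le r}\big|f^{(q)}_k(\phi)-(\Delta_*\phi)_k\big|=0 .
$$
*For fixed $\beta\in[\frac12,\beta_c)$ the same holds with $a\phi_k$ in place of $(\Delta_*\phi)_k$.*

As in [21], we measure errors by the relative entropy $\mathcal R(\pi\,|\,\pi')=\int\log(d\pi/d\pi')\,d\pi$ per unit volume.

**Theorem 2.3** (Error estimate). *Let $\tau_p=C_0\sum_{|l|>p}e^{-\theta|l|}$, and let $\bar\mu^{[p]}_\Lambda$ be the Gibbs measure of the finite-range Hamiltonian*
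$$
\bar H^{[p]}_\Lambda=\bar H^{(0)}_\Lambda+\dots+\bar H^{(p)}_\Lambda+\tau_p\|\phi\|^2 .
$$
*There is $C=C(J,a)$ such that for all $q\ge q_0$, $\frac12\le\beta\le\beta_c$, $p\ge0$ and $\Lambda$,*
$$
\frac1{|\bar\Lambda|}\Big[\mathcal R\big(\bar\mu^{[p]}_\Lambda\,\big|\,\bar\mu_\Lambda\big)+\mathcal R\big(\bar\mu_\Lambda\,\big|\,\bar\mu^{[p]}_\Lambda\big)\Big]\le Ce^{-\theta p/2}.
$$

**Remark 2.1.**

1. The error is normalized per cell. Per microscopic site it is smaller by a further factor $q^{-d}$.
2. The noise does not hide the signal. At $\beta_c$, (A2) shows that the infinite-volume variance of $M_k$ is at least a constant times $L^{-2}$, uniformly in $q\ge L$. Under (P2) the noise can thus be an arbitrarily small fraction of the block fluctuation.
3. Noise alone does not produce locality. For $q=1$ the Hessian at $\phi=0$ is $a-a^2G^\Lambda_\beta$, whose row sums diverge at $\beta_c$ as $\Lambda\uparrow\mathbb Z^d$.

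*Outline of the method.* Let $\Pi$ be the orthogonal projection onto functions that are constant on each cell, and let $P=1-\Pi$. Conditioning on $\phi$ adds a field and the term $-\frac12aq^{-2}\langle\sigma,\Pi\sigma\rangle$ to the exponent of the Ising measure. We lower $\beta$ by $\delta=a/2q^2$ and represent what remains by a Gaussian field. Its covariance is close to $\delta(J+1-2\Pi)\preceq2\delta P$, so the conditioning has removed the cell-constant modes from this field.

The field is log-concave if $2\delta\|P\Sigma P\|<1$ for every covariance matrix $\Sigma$ of the ferromagnet at $\beta-\delta$ in an external field. The susceptibility at $\beta_c-\delta$ is close to $1/\delta$. We therefore need to improve the bound $\|\Sigma\|\le\chi$ by more than a factor of two on the range of $P$. A sign argument gains a factor of almost two, and random pinning gains the rest.

## 3. Covariances in an arbitrary external field

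### 3.1. Correlation inequalities

We use the Griffiths, FKG and GHS inequalities [15], and two further results.

First, let $G$ be the two-point function of a finite zero-field ferromagnet. Lebowitz's inequality [22] and Aizenman's tree bound [1] state that
$$
\begin{aligned}
0&\le G(x,u)G(y,v)+G(x,v)G(y,u)-\operatorname{Cov}(\sigma_x\sigma_y,\sigma_u\sigma_v)\\
&\le2\sum_zG(x,z)G(y,z)G(u,z)G(v,z).
\end{aligned}\tag{3.1}
$$

Second, let $\Sigma$ be the covariance matrix of $\mu_{\Lambda,\beta,h}$, with $h$ arbitrary. The FKG inequality and the inequality of Ding, Song and Sun [12] give
$$
0\le\Sigma\le G^\Lambda_\beta. \tag{3.2}
$$
The ratio $\Sigma(x,v)/\Sigma(v,v)$ is half the difference between the conditional means of $\sigma_x$ given $\sigma_v=1$ and given $\sigma_v=-1$. It does not depend on $h_v$. Choosing $h_v$ so that $\sigma_v$ has mean zero, we obtain
$$
0\le\Sigma(x,v)/\Sigma(v,v)\le G^\Lambda_\beta(x,v). \tag{3.3}
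$$

Separating the term $x=0$ of $G_\beta$ and using (A1) gives
$$
(G_\beta JG_\beta)(0,0)\le3\epsilon,\qquad\beta\le\beta_c. \tag{3.4}
$$
As in [1], summing (3.1) then gives $(1-3\epsilon)\chi^2\le d\chi/d\beta\le\chi^2$, and $\chi$ diverges at $\beta_c$. Hence
$$
(1-3\epsilon)(\beta'-\beta)\le\chi(\beta)^{-1}-\chi(\beta')^{-1}\le\beta'-\beta,\qquad0\le\beta<\beta'\le\beta_c. \tag{3.5}
$$
In particular $1\le\beta_c\le2$.

### 3.2. Pinning and dilution

Fix $\beta_1<\beta_c$, and write $G=G_{\beta_1}$, $G^U=G^U_{\beta_1}$ and $\chi=\chi(\beta_1)$. In the rest of this section $\Sigma$ is the covariance matrix of any $\mu_{\Lambda,\beta',h}$ with $0\le\beta'\le\beta_1$, extended by zero to $\mathbb Z^d$. By (3.2), $0\preceq\Sigma\preceq\chi$. Also $0\preceq G\preceq\chi$.

Give each site an independent exponential clock of rate one, and let $S_\rho$ be the set of sites whose clock has rung by time $\rho$. The identity (3.6) below is the standard one for random pinning [23, 9].

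**Lemma 3.1** (Pinning). *For $\rho\ge0$, $\ \Sigma\le\mathbb E\,G^{\Lambda\setminus S_\rho}+\rho\,G\Sigma$.*

*Proof.* Sample $\sigma$ independently of the clocks. Let $\Sigma_\rho$ be its conditional covariance matrix given $S_\rho$ and the spins in $S_\rho$. This is the covariance matrix of an Ising model on $\Lambda\setminus S_\rho$ in some field, so (3.2) and (3.3) apply to it.

The conditional mean of $\sigma_x$ given one more spin $\sigma_v$ is affine in $\sigma_v$. The law of total covariance therefore gives
$$
-\frac d{d\rho}\mathbb E\,\Sigma_\rho(x,y)=\mathbb E\sum_{v\in\Lambda\setminus S_\rho}\frac{\Sigma_\rho(x,v)}{\Sigma_\rho(v,v)}\,\Sigma_\rho(v,y). \tag{3.6}
$$
The right side is nonnegative, so $\mathbb E\,\Sigma_\rho\le\Sigma$. By (3.3) the right side is then at most $(G\Sigma)(x,y)$. Integrate in $\rho$ and use $\Sigma_\rho\le G^{\Lambda\setminus S_\rho}$. $\square$

**Lemma 3.2** (Dilution). *For $\rho\ge0$ and finite $\Lambda$,*
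$$
\mathbb E\,G^{\Lambda\setminus S_\rho}\le G^\sharp:=G-(1-12\epsilon)\rho\,G^2+\rho^2G^3,
$$
*where the powers are matrix powers.*

*Proof.* We first remove one site. For finite $U$ and $v\in U$ we claim that
$$
\begin{aligned}
0&\le G^U(x,v)G^U(v,y)-\big[G^U(x,y)-G^{U\setminus v}(x,y)\big]\\
&\le2\beta_1\sum_zG(x,z)G(y,z)G(v,z)(JG)(v,z).
\end{aligned}\tag{3.7}
$$
The middle expression vanishes unless $x,y\in U\setminus v$, so assume this.

By symmetry, $G^U(x,y)-G^U(x,v)G^U(v,y)$ is the covariance of $\sigma_x$ and $\sigma_y$ given $\sigma_v=1$. By (3.2) it is at most $G^{U\setminus v}(x,y)$. This is the first inequality.

For the second, multiply all couplings at $v$ by $t\in[0,1]$, and call the resulting two-point function $G_t$. Then $G_t(x,v)$ is the magnetization at $x$ of the model on $U\setminus v$ in the field $t\beta_1J(\cdot-v)$. It vanishes at $t=0$ and is concave in $t$ by the GHS inequality. Consequently
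$$
G_t(x,v)\ge tG_1(x,v),\qquad \beta_1\sum_uJ(u-v)G_t(x,u)\ge\partial_tG_t(x,v)\big|_{t=0}\ge G_1(x,v).
$$
We have $\partial_tG_t(x,y)=\beta_1\sum_uJ(u-v)\operatorname{Cov}_t(\sigma_x\sigma_y,\sigma_u\sigma_v)$. By (3.1) and the last display, this is at least $2tG_1(x,v)G_1(y,v)$ minus the right side of (3.7). Integrating over $t$ proves (3.7).

Now take a finite $\Lambda'\supset\Lambda$ and put $U=\Lambda'\setminus S_\rho$. Then
$$
-\frac d{d\rho}\mathbb E\,G^U=\mathbb E\sum_{v\in U}\big(G^U-G^{U\setminus v}\big).
$$
Summing (3.7) over $v$ and using (3.4) and $\beta_1\le2$ gives
$$
\mathbb E\,(G^U)^2-12\epsilon\,G^2\le-\frac d{d\rho}\mathbb E\,G^U\le G^2. \tag{3.8}
$$
Let $E=G^{\Lambda'}-G^U\ge0$. The upper bound in (3.8) gives $\mathbb E\,E\le\rho G^2$. Since $(G^U)^2\ge(G^{\Lambda'})^2-EG^{\Lambda'}-G^{\Lambda'}E$, it follows that
$$
\mathbb E\,(G^U)^2\ge(G^{\Lambda'})^2-2\rho G^3 .
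$$
Integrating the lower bound in (3.8), we obtain
$$
\mathbb E\,G^{\Lambda\setminus S_\rho}\le\mathbb E\,G^U\le G^{\Lambda'}-\rho(G^{\Lambda'})^2+12\epsilon\rho\,G^2+\rho^2G^3 .
$$
Let $\Lambda'\uparrow\mathbb Z^d$. $\square$

### 3.3. Modes with zero cell averages

**Proposition 3.3.** *Let $\gamma=\|PGP\|/\chi$. For every $\Lambda$, $h$ and $\beta'\le\beta_1$,*
$$
\|P\Sigma P\|\le\tfrac12(1+\gamma)\chi .
$$
*If $\gamma\le10^{-3}$, then $\|P\Sigma P\|\le0.495\,\chi$.*

*Proof.* Let $g=Pg$ and $\|g\|=1$. Every matrix $R\ge0$ satisfies
$$
\langle g,Rg\rangle+\langle|g|,R|g|\rangle\ge0. \tag{3.9}
$$
Put $Y=\langle g,\Sigma g\rangle/\chi$ and $X=\langle|g|,\Sigma|g|\rangle/\chi$. Since $\Sigma\ge0$, we have $X\ge Y$. Taking $R=G-\Sigma$ in (3.9) gives $2Y\le X+Y\le1+\gamma$. This is the first assertion.

For the second, let $t=0.15$ and $\rho=t/\chi$. Lemmas 3.1 and 3.2 show that $R=G^\sharp+\rho G\Sigma-\Sigma\ge0$. Thus (3.9) gives
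$$
(X+Y)\chi\le\langle g,G^\sharp g\rangle+\rho\langle Gg,\Sigma g\rangle+\langle|g|,G^\sharp|g|\rangle+\rho\langle G|g|,\Sigma|g|\rangle. \tag{3.10}
$$
On $[0,\chi]$ the polynomial $u-(1-12\epsilon)\rho u^2+\rho^2u^3$ is increasing and at most $u$. So the first term in (3.10) is at most $\gamma\chi$, and the third is at most $(1-t+t^2+12\epsilon t)\chi$.

Since $\|Gg\|^2\le\chi\langle g,Gg\rangle\le\gamma\chi^2$, the second term is at most $t\sqrt\gamma\,\chi$. The Cauchy–Schwarz inequality for the form $\Sigma$ bounds the fourth term by
$$
\rho\,(\chi^3)^{1/2}(X\chi)^{1/2}=t\sqrt X\,\chi .
$$
Therefore
$$
Y+X-t\sqrt X\le1-t+t^2+12\epsilon t+\gamma+t\sqrt\gamma<0.88 .
$$
If $Y>0.495$, then also $X>0.495$, and the left side exceeds $0.99-0.15\sqrt{0.495}>0.884$. This is a contradiction. $\square$

**Lemma 3.4.** *If $q\ge L$ and $\beta_1\ge\frac12$, then*
$$
\gamma\le\frac{1+\epsilon}{1+c_1L^2\chi/(8q^2)},\qquad\|(1-J)\Pi\|\le2\sqrt{dL/q}.
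$$

*Proof.* Split $u=u_1+u_2$ into its Fourier components with $|\zeta|_2\le1/L$ and $|\zeta|_2>1/L$. The Poincaré inequality in each cell and (2.1) give
$$
\|Pu\|^2\le2q^2\|\nabla u_1\|^2+2\|u_2\|^2\le\frac{2q^2}{c_1L^2}\langle u,(1-J)u\rangle .
$$
Put $B=\chi^{-1}+\frac{\beta_1}2(1-J)$. Then $B\succeq\big(\chi^{-1}+c_1L^2/(8q^2)\big)P$. For $g=Pg$ it follows that
$$
\langle g,B^{-1}g\rangle=\sup_u\big[2\langle g,Pu\rangle-\langle u,Bu\rangle\big]\le\frac{\|g\|^2}{\chi^{-1}+c_1L^2/(8q^2)} .
$$
By (A2), $G\preceq(1+\epsilon)B^{-1}$, which proves the first bound.

For the second, let $u=\Pi u$ and $|y|\le L$. The shift by $y$, or by $-y$, moves at most a fraction $dL/q$ of the sites of a cell into another cell. Hence $\|u-u(\cdot+y)\|^2\le4(dL/q)\|u\|^2$. Average over $y$ with weights $J(y)$. $\square$

## 4. The conditioned system and effective interactions

### 4.1. A log-concave representation

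From now on $\Lambda$ is a finite union of cells. For $h\in\mathbb R^\Lambda$ define
$$
\nu_{\Lambda,h}(\sigma)\propto\exp\Big(\frac\beta2\langle\sigma,J\sigma\rangle-\frac a{2q^2}\langle\sigma,\Pi\sigma\rangle+\langle h,\sigma\rangle\Big).
$$
We have $\sum_kM_k^2=q^{-2}\langle\sigma,\Pi\sigma\rangle$. So the conditional law of $\sigma$ given $\phi$ is $\nu_{\Lambda,h(\phi)}$, where $h(\phi)=aq^{-(d+2)/2}\phi_k$ on $Q_k$. Differentiating (1.1) gives
$$
\begin{aligned}
f_{\Lambda,k}(\phi)&=a\phi_k-a\,\nu_{\Lambda,h(\phi)}(M_k),\\
\partial_k\partial_l\bar H_\Lambda(\phi)&=a\delta_{kl}-a^2\operatorname{Cov}_{\nu_{\Lambda,h(\phi)}}(M_k,M_l).
\end{aligned}\tag{4.1}
$$

We choose two constants $c$ and $\eta$.

- Under (P1), take $c=1$ and $\eta=10^{-3}$.
- Under (P2), take $c=V(0)/\sum_{x\ne0}V(x/L)$, which is $O(L^{-d})$. Define $\omega\in(0,\frac12)$ by $1-2\omega=(1+c_1/(8s))^{-1}$, and take $\eta=\omega/10$.

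In both cases $c\le1$ and $J+c\succeq0$. Set
$$
\delta=\frac a{(1+c)q^2},\qquad\beta_1=\beta_c-(1-\eta)\delta,\qquad q_0=\max\Big\{\frac{36dL}{\eta^2},\sqrt{2a}\Big\},\qquad\kappa_0=\frac{\eta a}2 .
$$
Under (2.3) we have $\beta_1\ge\frac12$ and $0\le\beta-\delta\le\beta_1$. With $\chi=\chi(\beta_1)$, (3.5) gives
$$
\frac{q^2}a\le\chi\le\frac1{(1-3\epsilon)(1-\eta)\delta}\le\frac{4q^2}a. \tag{4.2}
$$

Let $K$ be the restriction to $\mathbb R^\Lambda$ of
$$
\delta\big(J+c+2\eta-(1+c)\Pi\big).
$$
Let $F(h)$ be the logarithm of the partition function of $\mu_{\Lambda,\beta-\delta,h}$. Its Hessian $\Sigma_h$ is the covariance matrix of that measure.

**Lemma 4.1** (Convexity). *We have $\eta\delta\preceq K\preceq3\delta$, and $\Sigma_h\preceq(1-\eta)K^{-1}$ for every $h$.*

*Proof.* Write a vector as $u+w$ with $u=\Pi u$ and $w=Pw$. Since $J+c\succeq0$ and $\langle u,w\rangle=0$,
$$
\langle u+w,(J+c)(u+w)\rangle\ge(1+c)\|u\|^2-\|(1-J)u\|\,(\|u\|+2\|w\|).
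$$
By Lemma 3.4 and the choice of $q_0$,
$$
J+c-(1+c)\Pi\succeq-6\sqrt{dL/q}\succeq-\eta .
$$
Thus $K\succeq\eta\delta$. Since $J\preceq1$, we also have $K\preceq\delta(2\eta+(1+c)P)\preceq3\delta$. Using (4.2),
$$
\|K^{1/2}\Sigma_hK^{1/2}\|=\|\Sigma_h^{1/2}K\Sigma_h^{1/2}\|\le\frac{2\eta+(1+c)\|P\Sigma_hP\|/\chi}{(1-3\epsilon)(1-\eta)}. \tag{4.3}
$$
Lemma 3.4 and (4.2) give $\gamma\le(1+\epsilon)/(1+c_1L^2/(8a))$.

Under (P1), $\gamma\le10^{-3}$. By Proposition 3.3, (4.3) is at most $0.992/(0.9997\cdot0.999)<1-\eta$.

Under (P2), the first bound of Proposition 3.3 gives $\|P\Sigma_hP\|\le(1+\epsilon)(1-\omega)\chi$. We may take $\epsilon$ and $c$ arbitrarily small by increasing $L_0$. The resulting bound on (4.3) then approaches $(1-0.8\omega)/(1-0.1\omega)$, which is strictly less than $1-\eta$. $\square$

Consider the joint law of $(\sigma,\psi)\in\{\pm1\}^\Lambda\times\mathbb R^\Lambda$ with density proportional to
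$$
\exp\Big(\frac{\beta-\delta}2\langle\sigma,J\sigma\rangle+\langle h+\psi,\sigma\rangle-\frac12\langle\psi,K^{-1}\psi\rangle\Big).
$$
Since $\langle\sigma,\sigma\rangle$ is constant, the marginal law of $\sigma$ is $\nu_{\Lambda,h}$. Given $\sigma$, the field $\psi$ is Gaussian with mean $K\sigma$. Writing $m(h)=\nu_{\Lambda,h}(\sigma)$ for the vector of mean spins, we get
$$
\mathbb E\,\psi=K\,m(h). \tag{4.4}
$$
The marginal density of $\psi$ is proportional to $e^{-\mathcal V_h}$, where
$$
\mathcal V_h(\psi)=\tfrac12\langle\psi,K^{-1}\psi\rangle-F(h+\psi).
$$
By Lemma 4.1,
$$
\nabla^2\mathcal V_h(\psi)=K^{-1}-\Sigma_{h+\psi}\succeq\frac\eta{3\delta}. \tag{4.5}
$$

### 4.2. Decay of correlations

We pass from convexity to decay by a weighted contraction argument, in the spirit of Combes–Thomas [10] and Helffer–Sjöstrand [19]. Constants denoted by $C$ depend only on $J$ and $a$.

**Proposition 4.2.** *There is $\theta=\theta(J,a)>0$ such that, under (2.3), for all $\Lambda$ and $h$, all $u$ supported in $Q_k$ and all $v$ supported in $Q_l$,*
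$$
\big|\operatorname{Cov}_{\nu_{\Lambda,h}}(\langle u,\sigma\rangle,\langle v,\sigma\rangle)\big|\le Cq^2e^{-\theta|k-l|}\|u\|\,\|v\| .
$$

*Proof.* Let $W$ be multiplication by $e^{\theta|j-l|}$ on each cell $Q_j$. It commutes with $\Pi$. Since $q\ge L$, the kernel $J$ couples only equal or adjacent cells, so $\|WKW^{-1}-K\|\le\delta(e^\theta-1)$. Together with $K\succeq\eta\delta$, this gives for small $\theta$
$$
\|WK^{-1}W^{-1}-K^{-1}\|\le C\theta/\delta .
$$
By (3.2), the Schur test, Lemma A.1 and (4.2), for small $\theta$ and all $h$,
$$
\|W\Sigma_hW^{-1}-\Sigma_h\|\le\sum_xG_{\beta_1}(x)\big(e^{\theta(1+|x|/q)}-1\big)\le C\theta/\delta .
$$
In view of (4.5), we can fix $\theta>0$, independent of $q$, such that every average $\bar\Sigma$ of the matrices $\Sigma_h$ satisfies
$$
\langle z,W(K^{-1}-\bar\Sigma)W^{-1}z\rangle\ge\frac\eta{6\delta}\|z\|^2,\qquad \|W\bar\Sigma W^{-1}\|+\|WK^{-1}W^{-1}\|\le\frac C\delta. \tag{4.6}
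$$

For two fields $h,h'$, run the Langevin equations
$$
d\psi=-\nabla\mathcal V_h(\psi)\,dt+\sqrt2\,dB,\qquad d\psi'=-\nabla\mathcal V_{h'}(\psi')\,dt+\sqrt2\,dB
$$
with the same Brownian motion, each started in its stationary law. The difference $D=\psi-\psi'$ satisfies
$$
\dot D=-(K^{-1}-\bar\Sigma_t)D+\bar\Sigma_t(h-h'),
$$
where $\bar\Sigma_t$ is the average of $\nabla^2F$ over the segment from $h'+\psi'_t$ to $h+\psi_t$. By (4.6),
$$
\|WD_t\|\le e^{-\eta t/(6\delta)}\|WD_0\|+C\|W(h-h')\| .
$$
Take expectations and let $t\to\infty$. With (4.4) and (4.6) this yields
$$
\|W(m(h)-m(h'))\|\le C\delta^{-1}\|W(h-h')\| .
$$
Take $h'=h+tv$ and differentiate at $t=0$. The result follows because $Wv=v$, $W^{-1}u=e^{-\theta|k-l|}u$ and $\delta^{-1}\le2q^2/a$. $\square$

In the next lemma infinite fields are allowed. They correspond to conditioning on spins.

**Lemma 4.3.** *For $h,h'\in[-\infty,\infty]^\Lambda$ and $S\subset\Lambda$, the total variation distance between the laws of $(\sigma_x)_{x\in S}$ under $\nu_{\Lambda,h}$ and $\nu_{\Lambda,h'}$ is at most*
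$$
Cq^2\sum_{x\in S}\ \sum_{y:\,h_y\ne h'_y}e^{-\theta|x-y|/q}.
$$

*Proof.* By the triangle inequality we may assume that the fields differ at a single site $y$. If $y\in S$ the bound is trivial, so let $y\notin S$.

Changing $h_y$ changes the mean of $\sigma_x$ by at most the difference between its conditional means given $\sigma_y=1$ and given $\sigma_y=-1$. As in (3.3), this difference is $2\operatorname{Cov}(\sigma_x,\sigma_y)$, evaluated at the value of $h_y$ for which $\sigma_y$ has mean zero. By Proposition 4.2 it is at most $Cq^2e^{-\theta|x-y|/q}$ in absolute value.

This bound is uniform in the other fields, so it persists after conditioning on any other spins. Reveal the spins of $S$ one at a time, coupling the two conditional laws optimally at each step. $\square$

### 4.3. Proof of Theorem 2.1

*Part 1.* We have $M_k=\langle u,\sigma\rangle$ with $\|u\|=q^{-1}$. So (2.4) follows from (4.1) and Proposition 4.2. Integrating (2.4) gives
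$$
|f_{\Lambda,k}(\phi)-f_{\Lambda,k}(\phi')|\le C_0\sum_le^{-\theta|k-l|}|\phi_l-\phi'_l|, \tag{4.7}
$$
which implies (2.5). The sum of (2.2) over $p$ telescopes to $\int_0^1\langle\phi,\nabla\bar H_\Lambda(t\phi)\rangle\,dt=\bar H_\Lambda(\phi)$.

*Part 2.* Consider the conditioned system in a larger union of cells, or any infinite-volume Gibbs measure of it. Given the spins outside $\Lambda$, the law inside is $\nu_{\Lambda,h(\phi)+h^\partial}$. The field $h^\partial$ is supported within distance $L$ of $\Lambda^c$, because $\Pi$ does not couple different cells.

By Lemma 4.3, its effect on any fixed local function tends to zero as $\Lambda\uparrow\mathbb Z^d$, uniformly in $\phi$. Hence, for every $\phi$, the conditioned system has a unique infinite-volume Gibbs measure $\nu_\phi$. Moreover $f_{\Lambda,k}$ converges uniformly to
$$
f_k(\phi)=a\phi_k-a\,\nu_\phi(M_k).
$$
Uniqueness gives translation covariance. The bounds (4.7) and (2.5) pass to the limit.

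The $n$-th derivative in $\beta$ of $\nu_{\Lambda,h}(M_k)$ is a sum of joint cumulants of $M_k$ and $n$ bond variables $J(x-y)\sigma_x\sigma_y$. Suppose that the supports of these variables have total diameter $r$. They can then be split into two groups at distance at least $r/n-2q$.

A joint cumulant vanishes when the two groups are independent. By Lemma 4.3, each cumulant is therefore at most $C(q,n)e^{-\theta r/(nq)}$. So every derivative in $\beta$ is bounded uniformly in $\Lambda$, $h$ and $\beta$ in (2.3), and the limit is $C^\infty$.

*Part 3.* Let $\sigma$ be distributed according to an infinite-volume Gibbs measure, and let $\pi$ be its conditional law given $(\phi_l)_{l\notin D}$. The conditional density of $(\phi_k)_{k\in D}$ is
$$
\varrho\propto\int\exp\Big(-\frac a2\sum_{k\in D}(\phi_k-M_k)^2\Big)\,d\pi .
$$
Thus $-\partial_k\log\varrho=a\phi_k-a\tilde\pi(M_k)$, where $\tilde\pi$ is $\pi$ weighted by the integrand and normalized.

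By Bayes' formula and the DLR equations, $\pi$ is almost surely a Gibbs measure for the system conditioned on the cells outside $D$. Then $\tilde\pi$ is a Gibbs measure for the fully conditioned system, for every value of $(\phi_k)_{k\in D}$. By uniqueness, $\tilde\pi=\nu_\phi$. $\square$

## 5. The fixed point and the coarse-graining schemes

### 5.1. Proof of Theorem 2.2

Let $\bar\mu_q$ be the coarse-grained image of the infinite-volume free state at $\beta_c$.

*Step 1: Convergence of the measures.* This step is the classical argument of [1, 24]. By (A3), the covariance of $\bar\mu_q$ converges to $\Gamma$. In particular,
$$
\sup_q\bar\mu_q(\phi_k^2)<\infty. \tag{5.1}
$$
Let $X=\sum_k\lambda_kM_k$ be a finite sum with $\lambda_k\ge0$, and let $u_4$ be its fourth cumulant. By (A3),
$$
\sum_{x\in Q_k}G_{\beta_c}(x-z)\le Cq^2(1+|z/q-k|)^{2-d}.
$$
The tree bound (3.1) then gives $|u_4|\le C(\lambda)\,q^{4-d}$.

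The Lee–Yang product representation [24] has the form $\mathbb Ee^{tX}=e^{bt^2}\prod_j(1+t^2/\alpha_j^2)$ with $b\ge0$ and real $\alpha_j$. It implies, for real $t$,
$$
0\le\tfrac12t^2\,\mathbb EX^2-\log\mathbb Ee^{tX}\le\tfrac1{24}t^4|u_4| .
$$
Every subsequential limit of $(M_k)$ therefore has an entire Laplace transform that is Gaussian on the positive orthant. Hence the finite-dimensional laws of $\bar\mu_q$ converge to those of $\bar\mu_*$.

*Step 2: The fixed-point Hamiltonian.* For a constant $A'>0$,
$$
\hat\Gamma(\zeta)=\frac1a+A'\sum_{n\in\mathbb Z^d}\frac1{|\zeta+2\pi n|_2^2}\prod_{i=1}^d\frac{4\sin^2(\zeta_i/2)}{(\zeta_i+2\pi n_i)^2}.
$$
Away from $2\pi\mathbb Z^d$ this function is real analytic and positive. Near $0$, the function $|\zeta|_2^2\hat\Gamma(\zeta)$ is real analytic and positive. So $1/\hat\Gamma$ is real analytic and periodic, and $\Delta_*$ decays exponentially.

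Decrease $\theta$, if necessary, so that $|\Delta_*(l)|\le Ce^{-\theta|l|}$. Let $\mathcal X$ be the separable Banach space with norm $\sum_le^{-\theta|l|}|\phi_l|$. The measure $\bar\mu_*$ is carried by $\mathcal X$.

It also gives positive mass to every open ball of $\mathcal X$. Indeed, the norm of the part outside a large cube is small with positive probability, and each coordinate inside the cube contains an independent normal summand.

*Step 3: Convergence of the Hamiltonians.* By (4.7), the functions $f^{(q)}_0$ are uniformly Lipschitz on $\mathcal X$ and vanish at $0$. Every subsequence therefore has a further subsequence converging, uniformly on compact sets, to a Lipschitz function $f_*$.

Let $\Phi$ be a smooth, compactly supported function of finitely many coordinates, including $\phi_0$. By part 3 of Theorem 2.1,
$$
\bar\mu_q(\partial_0\Phi)=\bar\mu_q(\Phi f^{(q)}_0).
$$
By (4.7) and (5.1), replacing $f^{(q)}_0(\phi)$ by $f^{(q)}_0(\phi^{0,p})$ causes an error that vanishes as $p\to\infty$, uniformly in $q$. For fixed $p$ we can pass to the limit using Step 1 and (5.1). Hence
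$$
\bar\mu_*(\partial_0\Phi)=\bar\mu_*(\Phi f_*).
$$
Gaussian integration by parts gives the same identity with $(\Delta_*\phi)_0$ in place of $f_*$. So $f_*(\phi)=(\Delta_*\phi)_0$ almost surely. Both sides are continuous and $\bar\mu_*$ has full support, so they agree on all of $\mathcal X$.

The limit does not depend on the subsequence, and $\{\|\phi\|_\infty\le r\}$ is compact in $\mathcal X$. This proves the assertion at $\beta_c$.

For $\beta<\beta_c$ we have $\mathbb EM_k^2\le\chi(\beta)q^{-2}\to0$. The limiting measure is then a product of normal laws with variance $1/a$, and Step 3 applies with $\Delta_*$ replaced by $a$. $\square$

### 5.2. Proof of Theorem 2.3

By (2.5) and the Schur test,
$$
\Big|\sum_{j>p}\bar H^{(j)}_\Lambda(\phi)\Big|\le\tau_p\|\phi\|^2 .
$$
Thus $w=\bar H^{[p]}_\Lambda-\bar H_\Lambda$ satisfies $0\le w\le2\tau_p\|\phi\|^2$. In particular $\bar\mu^{[p]}_\Lambda$ is well defined. In the sum of the two relative entropies the partition functions cancel, which leaves
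$$
\bar\mu_\Lambda(w)-\bar\mu^{[p]}_\Lambda(w)\le2\tau_p\sum_{k\in\bar\Lambda}\bar\mu_\Lambda(\phi_k^2).
$$
Since $G^\Lambda_\beta\le G_{\beta_c}$, each second moment is bounded by (5.1). Finally, $\tau_p\le Ce^{-\theta p/2}$. $\square$

**Remark 5.1.** By (2.2) and (4.1), the terms of the scheme are built from expectations of a single block magnetization in the conditioned system. By Lemma 4.3, these can be computed to accuracy $e^{-\theta p}$ in a window whose side is $O(p+\log q)$ cells, whatever the size of $\Lambda$.

## Appendix A: Exponential moments of the two-point function

The induction below is modeled on the approach of [13]. We use (A2) at each step to keep the exact length scale $\sqrt\chi$.

**Lemma A.1.** *If $\epsilon$ is smaller than an absolute constant, there is $t_*=t_*(J)>0$ such that for all $\beta<\beta_c$,*
$$
\sum_xG_\beta(x)\,e^{t_*|x|/\sqrt{\chi(\beta)}}\le5d\,\chi(\beta).
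$$

*Proof.* Define $b_0=0$ and $b_{n+1}=b_n+1/(2\chi_n)$, where $\chi_n=\chi(b_n)$. By (3.5), $b_n\uparrow\beta_c$ and $1.9\le\chi_{n+1}/\chi_n\le2$. Put $t_n=t_0/\sqrt{\chi_n}$, with $t_0\le0.1/L$ to be chosen, and
$$
m_n(t)=\sum_x(\cosh tx_1-1)\,G_{b_n}(x).
$$
We prove by induction that $m_n(t_n)\le0.01\chi_n$. For $n=0$ the left side vanishes.

We use the finite-difference form of Lebowitz's bound [13, (I.1)]:
$$
G_{\beta'}\le G_\beta+(\beta'-\beta)\,G_\beta JG_{\beta'},\qquad\beta\le\beta'<\beta_c .
$$
Iterating it gives
$$
G_{b_{n+1}}\le\sum_{j\ge0}\Big(\frac{G_{b_n}J}{2\chi_n}\Big)^jG_{b_n}.
$$
The right side has total mass $2\chi_n$. On even functions, summation against $\cosh tx_1$ is multiplicative under convolution. Also $\sum_xJ(x)\cosh t_nx_1\le1.01$. The induction hypothesis therefore gives
$$
m_{n+1}(t_n)\le\Big(\frac{1.01}{1-1.01^2/2}-2\Big)\chi_n\le0.04\,\chi_{n+1}.
$$

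There are absolute constants $u_0\ge1$ and $C_1$ such that, for all real $u$,
$$
\cosh\tfrac34u-1\le\tfrac18(\cosh u-1)+C_1\big(1-\cos(u/u_0)\big).
$$
To see this, choose $u_0$ so that the first term suffices for $|u|\ge u_0$, and then choose $C_1$ to cover $|u|\le u_0$.

We have $t_{n+1}\le\frac34t_n$. Apply the inequality with $u=t_nx_1$, and let $\zeta=(t_n/u_0,0,\dots,0)$. This gives
$$
m_{n+1}(t_{n+1})\le0.005\,\chi_{n+1}+C_1\big(\chi_{n+1}-\hat G_{b_{n+1}}(\zeta)\big).
$$
By the lower bound in (A2), the last difference is at most $(\epsilon+2L^2t_0^2)\chi_{n+1}$. The induction closes if $C_1(\epsilon+2L^2t_0^2)\le0.005$.

Finally, for $b_n\le\beta\le b_{n+1}$ we have $G_\beta\le G_{b_{n+1}}$ and $\chi_{n+1}\le2\chi(\beta)$. Since $e^{t|x|}\le2\sum_i\cosh tx_i$, the lemma follows with $t_*=t_0/\sqrt2$. $\square$

## References

1. M. Aizenman, *Geometric analysis of $\varphi^4$ fields and Ising models*, Comm. Math. Phys. 86 (1982), 1–48.
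2. F. Arz, *Cluster representation of renormalization group transformations and a rigorous proof for convergence of the RG-flow of the Ising model to trivial fixed points away from criticality*, arXiv:2608.18862.
3. R. Bauerschmidt and T. Bodineau, *A very simple proof of the LSI for high temperature spin systems*, J. Funct. Anal. 276 (2019).
4. R. Bauerschmidt and B. Dagallier, *Log-Sobolev inequality for near critical Ising models*, Comm. Pure Appl. Math. 77 (2024).
5. T. L. Bell and K. G. Wilson, *Finite-lattice approximations to renormalization groups*, Phys. Rev. B 11 (1975), 3431.
6. G. Benfatto, E. Marinari and E. Olivieri, *Some numerical results on the block spin transformation for the 2D Ising model at the critical point*, J. Stat. Phys. 78 (1995), 731–757.
7. L. Bertini, E. N. M. Cirillo and E. Olivieri, *Renormalization-group transformations under strong mixing conditions: Gibbsianness and convergence of renormalized interactions*, J. Stat. Phys. 97 (1999), 831–915.
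8. M. Cassandro and G. Gallavotti, *The Lavoisier law and the critical point*, Nuovo Cimento B 25 (1975), 691–705.
9. Y. Chen and R. Eldan, *Localization schemes: a framework for proving mixing bounds for Markov chains*, arXiv:2203.04163.
10. J. M. Combes and L. Thomas, *Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators*, Comm. Math. Phys. 34 (1973), 251–270.
11. J. Dimock, *The renormalization group according to Balaban, I. Small fields*, Rev. Math. Phys. 25 (2013).
12. J. Ding, J. Song and R. Sun, *A new correlation inequality for Ising models with external fields*, Probab. Theory Related Fields 186 (2023), 477–492.
13. H. Duminil-Copin, A. Markar, R. Panis and G. Slade, *A random walk approach to high-dimensional critical phenomena*, arXiv:2605.21438.
14. A. C. D. van Enter, R. Fernández and A. D. Sokal, *Regularity properties and pathologies of position-space renormalization-group transformations*, J. Stat. Phys. 72 (1993), 879–1167.
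15. R. Fernández, J. Fröhlich and A. D. Sokal, *Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory*, Springer, 1992.
16. K. Gawędzki and A. Kupiainen, *Massless lattice $\varphi^4_4$ theory: rigorous control of a renormalizable asymptotically free model*, Comm. Math. Phys. 99 (1985), 197–252.
17. R. B. Griffiths and P. A. Pearce, *Mathematical properties of position-space renormalization-group transformations*, J. Stat. Phys. 20 (1979), 499–545.
18. K. Haller and T. Kennedy, *Absence of renormalization group pathologies near the critical temperature. Two examples*, J. Stat. Phys. 85 (1996), 607–637.
19. B. Helffer and J. Sjöstrand, *On the correlation for Kac-like models in the convex case*, J. Stat. Phys. 74 (1994), 349–409.
20. M. Heydenreich, R. van der Hofstad and A. Sakai, *Mean-field behavior for long- and finite range Ising model, percolation and self-avoiding walk*, J. Stat. Phys. 132 (2008), 1001–1049.
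21. M. A. Katsoulakis, P. Plecháč, L. Rey-Bellet and D. K. Tsagkarogiannis, *Coarse-graining schemes and a posteriori error estimates for stochastic lattice systems*, M2AN Math. Model. Numer. Anal. 41 (2007), 627–660.
22. J. L. Lebowitz, *GHS and other inequalities*, Comm. Math. Phys. 35 (1974), 87–92.
23. A. Montanari, *Estimating random variables from random sparse observations*, Eur. Trans. Telecommun. 19 (2008), 385–403.
24. C. M. Newman, *Inequalities for Ising models and field theories which obey the Lee–Yang theorem*, Comm. Math. Phys. 41 (1975), 1–9.
25. A. Sakai, *Lace expansion for the Ising model*, Comm. Math. Phys. 272 (2007), 283–344.
26. A. Sakai, *Correct bounds on the Ising lace-expansion coefficients*, Comm. Math. Phys. 392 (2022), 783–823.
27. K. G. Wilson and J. Kogut, *The renormalization group and the $\epsilon$ expansion*, Phys. Rep. 12 (1974), 75–199.
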